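# Sharp lower bounds on the number of resonances in odd dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ be odd. An obstacle or a compactly supported potential in $\mathbb R^d$ has at most $Cr^d$ resonances of modulus at most $r$. We prove the matching lower bound $cr^d$, for all large $r$, for every convex or strictly star-shaped obstacle in $\mathbb R^3$, for almost every parallel body of an arbitrary smooth obstacle in $\mathbb R^3$, and for every centrally symmetric obstacle in any odd dimension. We also prove it for every even potential of one sign, and for an explicit class of potentials that is dense in $C_c^\infty(\mathbb R^d;\mathbb R)$.

## 1. Introduction

Throughout, $d\ge3$ is odd, $B_r$ is the ball of radius $r$ about $0$, and $|X|$ is Lebesgue measure. An *obstacle* $K$ is the closure of a nonempty bounded open set with Lipschitz boundary such that $\Omega=\mathbb R^d\setminus K$ is connected. A *potential* $V$ is a real, bounded, compactly supported function that is not zero almost everywhere.

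Let $P$ be the Dirichlet or Neumann Laplacian on $\Omega$, or $-\Delta+V$ on $\mathbb R^d$. Its resonances are the poles of the meromorphic continuation of $(P-\lambda^2)^{-1}$ from $\operatorname{Im}\lambda>0$ to $\mathbb C$. Let $n(r)$ count those with $|\lambda|\le r$, with multiplicity. The problem is whether there are $c,C>0$ such that

$$c\,r^d\le n(r)\le C\,r^d\qquad\text{for all large } r. \tag{$*$}$$

### Previous results

The upper bound is due to Melrose [M] for obstacles and Zworski [Z2] for potentials; see also [SZ1, Vo]. The lower bound has remained open.

For obstacles, the best general bound is $n(r)\ge cr^{d-1}$, due to Lax and Phillips [LP] and Beale [B]. The bound $(*)$ is known for balls [Z1, S2] and under certain trapping assumptions [S1]. For a class of strictly convex obstacles, Sjöstrand and Zworski [SZ3] count the resonances in bands near the real axis, which again gives order $r^{d-1}$. In even dimensions Christiansen [C3] proved the sharp bound for all smooth obstacles. Her introduction reviews the odd-dimensional problem.

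For potentials, $(*)$ is conjectured to hold always; see [Z4, §2]. The explicit examples known are radial $C^2$ potentials with a jump at the boundary of their support [Z1, DV]. Lower bounds of order $r^{d-1}$ for potentials of one sign are in [LP, Va]. The order of growth is $d$ for generic potentials [C2, CH]. Dinh and Vu [DV] obtained asymptotics outside a pluripolar set in holomorphic families containing one of the radial examples. Cunningham [Cu] deduced a sharp $\limsup$ for Baire-generic potentials. These generic results do not decide $(*)$ for any given potential.

### New results

An obstacle $K$ is *star-shaped with respect to a ball* $B$ if it contains every segment from a point of $B$ to a point of $K$. This includes all convex bodies, and all $C^1$ bodies with $x\cdot\nu>0$ on the boundary, where $\nu$ is the outer normal.

For a bounded set $X$ of positive measure put

$$\operatorname{sym}(X)=\max_{x\in\mathbb R^d}\frac{|X\cap(2x-X)|}{|X|}\in(0,1],\qquad 
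\theta_d=\frac{(d-3)!!}{(d-2)!!}\Big(\frac2e\Big)^d .$$

Call $K$ *admissible* if $d\equiv3\pmod 4$ or $\operatorname{sym}(K)>\theta_d$. Thus **every obstacle in $\mathbb R^3$ is admissible**. In the remaining dimensions the threshold is small: $\theta_5<0.15$ and $\theta_9<0.03$.

**Theorem 1.** For Dirichlet or Neumann boundary conditions, $(*)$ holds in the following cases.

- **(a)** $K$ is symmetric about a point.
- **(b)** $K$ is admissible and star-shaped with respect to a ball.
- **(c)** $K=K_t$ and $t$ lies outside a set of logarithmic capacity zero. Here $(K_t)_{0\le t\le1}$ is any family of admissible obstacles such that, for some $a>0$, $K_t+\overline B_{a(t'-t)}\subset K_{t'}$ whenever $t<t'$.

Sets of logarithmic capacity zero have Hausdorff dimension zero. Part (c) applies to the small parallel bodies of any smooth obstacle in $\mathbb R^3$, whatever its topology.

Call a potential $V_0\ge0$ a *convex profile* if its nonempty superlevel sets $\{V_0>s\}$, $s>0$, are convex and contain a common ball.

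**Theorem 2.** In every odd dimension $d\ge3$, $(*)$ holds for $-\Delta+V$ in the following cases.

- **(a)** $V$ has one sign and $V(-x)=V(x)$.
- **(b)** $V=\pm(gV_0+V_1)$, where $V_0$ is a convex profile, $g\in C^1(\mathbb R^d)$ is positive, and $V_1$ is any real bounded function with compact support in the interior of $\{V_0>0\}$.
- **(c)** $V=tW$, where $W$ is any potential of one sign and $t\in\mathbb R$ lies outside a set of logarithmic capacity zero.

Part (b) covers every $C^1$ function on a convex body that has no zero on the boundary, extended by zero.

It also gives smooth examples. Let $W$ be any potential with $\operatorname{supp}W\subset B_R$, and let $\chi=\exp(-1/(R^2-|x|^2))1_{B_R}$. Then $W+\delta\chi$ satisfies $(*)$ for *every* $\delta\neq0$: take $V_0=\min(\chi,\chi(0)/2)$. So this class is dense in $C_c^\infty(\mathbb R^d;\mathbb R)$.

We do not prove $(*)$ for every obstacle or for every potential. In particular, we do not know whether the exceptional sets in (c), or the admissibility condition, can be removed.

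### Method

Our setup has a parallel in the scheme of Kirsten and Loya [KL]. They cut along a hypersurface and form the sum of the two Dirichlet-to-Neumann maps. They compare two such sums that differ by a smoothing operator, and recover spectral sums from a contour integral of the relative logarithmic derivative as the geometry is stretched.

For a Dirichlet obstacle, one can cut along $\partial K$ and compare the sum $R_\sigma$ for $-\Delta+\sigma^2$ with its continuation $R_{-\sigma}$. The relative determinant is the scattering determinant, and increasing $\sigma$ amounts to dilating $K$. In [KL] the smoothing difference is exponentially small. Here it is exponentially large, and we show that this forces $cr^d$ zeros.

The determinant has the form $\prod_j(1+\mu_j)$ with real $\mu_j$ of both signs, a structure found by Lax and Phillips [LP]. Growth of the determinant along a ray was used to count resonances in [C2]. The difficulty in odd dimensions is that eigenvalues near $-1$ could cancel that growth. We avoid them by parity in (a), and in (b) and (c) we show that they move away from $-1$ at a definite rate.

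## 2. A criterion from a contour integral

### Standard facts

Our operators are black-box perturbations in the sense of [SZ1] and [DZ, Ch. 4], and they have no positive eigenvalues.

If $P$ commutes with $x\mapsto-x$, we use two further black-box operators. Let $P^+$ be the direct sum of $P$ on even functions and the free Laplacian on odd functions. Define $P^-$ with the parities exchanged. The free resolvent has no poles, so the resonances of $P^\pm$ are among those of $P$, counted with multiplicity. The scattering matrix of $P^\pm$ equals that of $P$ on functions of parity $\pm$, and is the identity on the other parity.

Let $S(\lambda)$ be the scattering matrix of any of these operators, acting on $L^2(\mathbb S^{d-1})$, and let $s=\det S$. We use three known facts.

**(S1)** The function $s$ is a quotient of entire functions of finite order [Z3]. It satisfies $s(\lambda)s(-\lambda)=1$, and $|s|=1$ on $\mathbb R$. In $\operatorname{Im}\lambda>0$ it has finitely many poles, all on $i\mathbb R$. With finitely many exceptions, its zeros there are the negatives of the resonances, with the same multiplicities. Also $n(r)=O(r^d)$. See [S2, §§2–3].

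**(S2)** Let $\operatorname{Im}\lambda>0$, with $\lambda^2$ not an eigenvalue. Write the solution of $(P-\lambda^2)\psi=0$ with incident wave $e^{i\lambda\omega'\cdot x}$, outside a ball, as
$$\psi=e^{i\lambda\omega'\cdot x}-(-\Delta-\lambda^2)^{-1}\rho_{\omega'},$$
where $\rho_{\omega'}$ is a compactly supported distribution. Then $S(\lambda)-1$ has kernel
$$(2i)^{-1}(2\pi)^{1-d}\lambda^{d-2}\,\rho_{\omega'}\big(e^{-i\lambda\omega\cdot x}\big).$$
This is [DZ, Theorem 4.26] for one choice of $\rho_{\omega'}$. Two choices differ by $-\Delta-\lambda^2$ applied to a compactly supported distribution, so they give the same kernel.

**(S3)** On $\mathbb R$ write $s=e^{-i\Theta}$ with $\Theta$ continuous. Suppose that the reference operator, obtained by placing the scatterer in a large flat torus $\mathbb T$, has
$$(2\pi)^{-d}|B_1|\,\big(|\mathbb T|-\operatorname{vol}(P)\big)\lambda^d+o(\lambda^d)$$
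eigenvalues below $\lambda^2$, for a constant $\operatorname{vol}(P)$. Then, as $\lambda\to+\infty$,
$$\Theta(\lambda)=\tau_d\operatorname{vol}(P)\,\lambda^d+o(\lambda^d),\qquad \tau_d=(2\pi)^{1-d}|B_1|.$$
This is due to Christiansen [C1]; see [S2, (10)–(11)].

By Weyl's law, which holds for Lipschitz boundaries [NS], $\operatorname{vol}(P)=|K|$ for obstacles and $\operatorname{vol}(P)=0$ for potentials.

Moreover, $\operatorname{vol}(P^\pm)=\frac12\operatorname{vol}(P)$. To see this, extend test functions supported in the half $x_1>0$ of the torus evenly or oddly. Min–max shows that each parity carries at least half of the leading Weyl term, hence exactly half.

### The criterion

Set $D(\sigma)=s(i\sigma)$, so that $D(iy)=e^{i\Theta(y)}$ for real $y$.

**Proposition 3.** Suppose that, for all large $\sigma>0$, $D(\sigma)$ is real and
$$\log|D(\sigma)|\ge\gamma\sigma^d-E(\sigma),$$
where $\gamma>(-1)^{(d-1)/2}\tau_d\operatorname{vol}(P)$, $E\ge0$, and
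$$\int^\infty E(\sigma)\,\sigma^{-d-1/2}\,d\sigma<\infty. \tag{1}$$
Then $(*)$ holds.

*Proof.* By analytic continuation, $D$ is real on $\mathbb R$. By (S1) and Hadamard factorization, there are $p$ and radii $R_l\to\infty$ such that $|D'/D|\le R_l^p$ on $|\sigma|=R_l$. Integrating along the arc from $iR_l$ gives $\log|D(R_l)|=O(R_l^{p+1})$.

Fix an integer $M>\max(p+1,d)$, and put
$$F(\sigma)=(1+\sigma/r)^{-M},\qquad k_r=-F'=\frac Mr(1+\sigma/r)^{-M-1}.$$
Let $\sigma_j$ be the zeros of $D$ in the open first quadrant.

Integrate $FD'/D$ around the quarter disc of radius $R_l$, indented at the real zeros and poles of $D$, and take real parts. As the indentations shrink, their contributions become purely imaginary, because $F$ is real on $\mathbb R$. The contribution of the arc tends to zero as $l\to\infty$. Hence
$$-2\pi\sum_j\operatorname{Im}F(\sigma_j)=\mathrm{p.v.}\!\int_0^\infty F\,(\log|D|)'\,dx+\int_0^\infty\operatorname{Im}F(iy)\,\Theta'(y)\,dy,$$
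where integrals to infinity are limits along $R_l$.

Now integrate by parts. The boundary terms at $0$ vanish because $|D(0)|=1$ and $F(0)$ is real. Those on the two sides of a real zero or pole cancel in the limit. We obtain
$$-2\pi\sum_j\operatorname{Im}F(\sigma_j)=\int_0^\infty k_r(x)\log|D(x)|\,dx+\int_0^\infty\operatorname{Re}k_r(iy)\,\Theta(y)\,dy. \tag{2}$$

Let $I=\int_0^\infty k_1(x)x^d\,dx>0$. Rotating the contour gives
$$\int_0^\infty k_1(iy)\,y^d\,dy=(-1)^{(d+1)/2}I.$$
Since $\sup_{x>0}x^{d+1/2}k_r(x)=O(r^{d-1/2})$, condition (1) gives $\int^\infty k_rE=O(r^{d-1/2})$. A fixed bounded interval contributes $O(1/r)$ to the integrals in (2). As $k_r>0$ on $[0,\infty)$, the hypothesis and (S3) yield
$$2\pi\sum_j|F(\sigma_j)|\ge\big(\gamma-(-1)^{(d-1)/2}\tau_d\operatorname{vol}(P)\big)I\,r^d-o(r^d).$$

We finish by a Tauberian step in the manner of [SZ2]. We have $|F(\sigma_j)|\le\min(1,(r/|\sigma_j|)^M)$. By the upper bound in (S1) and a dyadic decomposition, the zeros with $|\sigma_j|>Lr$ contribute at most $CL^{d-M}r^d$ to the sum. For a large fixed $L$, it follows that $n(Lr)\ge cr^d$ for all large $r$. ∎

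## 3. The determinant for real $\sigma$

Let $\sigma\ge1$. For potentials assume also that $\sigma^2\ge2\|V\|_\infty$. Write $G=(-\Delta+\sigma^2)^{-1}$. For $f\in L^2(\mathbb S^{d-1})$ set
$$u=u_f(x)=\int_{\mathbb S^{d-1}}e^{\sigma\omega\cdot x}f(\omega)\,d\omega,\qquad (Jf)(\omega)=f(-\omega).$$

Write the solution with incident wave $u$ as $\psi=u-G\rho$ outside a ball, and put $q_\sigma(f)=\rho(\bar u)$. Let $\mathcal A_\sigma$ be the operator with quadratic form $q_\sigma$. By (S2),
$$S(i\sigma)=1+(-1)^{(d+1)/2}\,b\,\sigma^{d-2}\mathcal A_\sigma J,\qquad b=\tfrac12(2\pi)^{1-d}. \tag{3}$$
We compute $q_\sigma$ in each case. Let $\chi\in C_c^\infty$ equal $1$ near the scatterer.

**Dirichlet obstacles.** Let $v\in H^1(\mathbb R^d)$ equal $u$ on $K$ and solve $\Delta v=\sigma^2v$ in $\Omega$. Take $\rho=(-\Delta+\sigma^2)v$. Since $\chi u-v\in H_0^1(\Omega)$, we have $\rho(\chi\bar u)=\int|\nabla v|^2+\sigma^2|v|^2$. Thus
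$$q_\sigma(f)=\min\Big\{\int_{\mathbb R^d}|\nabla w|^2+\sigma^2|w|^2:\ w\in H^1(\mathbb R^d),\ w=u\text{ on }K\Big\}. \tag{4}$$

Equivalently, $q_\sigma(f)=\langle R_\sigma u,u\rangle_{\partial K}$, where $R_\sigma$ is the sum of the interior and exterior Dirichlet-to-Neumann maps. As in [KL, §4], $R_\sigma^{-1}$ is the restriction of the kernel of $G$ to $\partial K$. Continuing that kernel from $\sigma$ to $-\sigma$ adds $(-1)^{(d+1)/2}b\sigma^{d-2}\int e^{\sigma\omega\cdot(x-y)}d\omega$. So (3) says that $D(\sigma)=\det(R_\sigma R_{-\sigma}^{-1})$.

**Neumann obstacles.** Let $v\in H^1(\Omega)$ solve $\Delta v=\sigma^2v$ with $\partial_\nu v=\partial_\nu u$ on $\partial K$. Extend $v$ by $u$ on $K$, and take $\rho=(-\Delta+\sigma^2)v$. Green's formula, with exterior traces of $v$, gives
$$q_\sigma(f)=\int_{\partial K}(v\,\partial_\nu\bar v-\bar u\,\partial_\nu u)
=-\int_\Omega(|\nabla v|^2+\sigma^2|v|^2)-\int_K(|\nabla u|^2+\sigma^2|u|^2).$$
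It follows that
$$-q_\sigma(f)=\min\Big\{\int_{\mathbb R^d}|p|^2+\sigma^{-2}|\operatorname{div}p|^2:\ p\in H(\operatorname{div};\mathbb R^d),\ p=\nabla u\text{ on }K\Big\}. \tag{5}$$
Indeed, the field equal to $\nabla u$ on $K$ and $\nabla v$ on $\Omega$ lies in $H(\operatorname{div})$, because its normal traces agree. Integration by parts shows that it is orthogonal, for the norm in (5), to every field vanishing on $K$. So it is the minimizer.

**Potentials.** Here $\rho=V\psi$ and $\psi=u-G\rho$. Hence
$$q_\sigma(f)=\langle V(1+GV)^{-1}u,u\rangle=\int V|\psi|^2+\langle G\rho,\rho\rangle. \tag{6}$$
If $V=\pm tW$ with $t>0$ and $W\ge0$, put $Z=W^{1/2}GW^{1/2}$. Then $0\le tZ\le\frac12$, and
$$\pm q_\sigma(f)=\big\langle t(1\pm tZ)^{-1}W^{1/2}u,\,W^{1/2}u\big\rangle. \tag{7}$$

### Definite scatterers

For a bounded measurable set $X$, let $Q_X$ be the operator with quadratic form $\int_X|u_f|^2$. Say that $P$ is *definite on $X$* if $|X|>0$ and there are a sign $\varsigma$ and $c>0$ such that $\varsigma\mathcal A_\sigma\ge cQ_X$ for all large $\sigma$.

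By (4) and (5), an obstacle is definite on $K$. By (7), a potential of one sign is definite on $\{|V|>\delta\}$ for small $\delta>0$.

For a definite scatterer set $A(\sigma)=\varsigma b\sigma^{d-2}\mathcal A_\sigma$ and $\varepsilon=(-1)^{(d+1)/2}\varsigma$. Then, with $\kappa>0$ independent of $\sigma$,
$$D(\sigma)=\det(1+\varepsilon A(\sigma)J),\qquad A(\sigma)\ge\kappa Q_X. \tag{8}$$

The eigenvalues of $A(\sigma)$, in decreasing order, satisfy
$$\lambda_j(A(\sigma))\le C\exp\big(C\sigma-cj^{1/(d-1)}\big). \tag{9}$$
To prove this, take $w=\chi u$ in (4), take $p=\chi\nabla u$ in (5), or use (6). In each case
$$|q_\sigma(f)|\le C\sigma^2\sup_{B_R}(|u|+|\nabla u|)^2$$
for a fixed $R$. The supremum is always at most $Ce^{C\sigma}\|f\|^2$. If $f$ is orthogonal to the polynomials of degree at most $L$, Taylor expansion of the exponential gives, on $B_R$,
$$|u|+|\nabla u|\le C\sigma\|f\|\sum_{k\ge L}\frac{(\sigma R)^k}{k!}\le C\sigma e^{e\sigma R-L}\|f\|.$$
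These $f$ form a subspace of codimension $O((L+1)^{d-1})$, so min–max gives (9). The constants are uniform over obstacles in a fixed ball, and over uniformly bounded potentials supported in a fixed ball.

### Separating growth from cancellation

For a trace class operator $A\ge0$, let $\mu_j^\pm(A)$ be the positive eigenvalues of $\pm A^{1/2}JA^{1/2}$, in decreasing order and padded with zeros. The nonzero numbers $\pm\mu_j^\pm(A)$ are the nonzero eigenvalues of $AJ$. Since $\pm J\le1$, we have $\mu_j^\pm(A)\le\lambda_j(A)$.

We use the comparison principle of [LP]:
$$0\le A\le A'\quad\Longrightarrow\quad\mu_j^\pm(A)\le\mu_j^\pm(A'). \tag{10}$$
For the proof, write $A^{1/2}=T(A')^{1/2}$ with $\|T\|\le1$. Then $A^{1/2}JA^{1/2}=T(A')^{1/2}J(A')^{1/2}T^*$, and min–max applies.

Put $h(\mu)=\log\dfrac{1+\mu}{|1-\mu|}\in[0,\infty]$ for $\mu\ge0$, and define
$$\Phi(A)=\sum_{j,\pm}\log(1+\mu_j^\pm(A)),\qquad \mathcal E(A)=\sum_jh(\mu_j^{-\varepsilon}(A)).$$
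By (8), $D(\sigma)$ is real and
$$\log|D(\sigma)|=\Phi(A(\sigma))-\mathcal E(A(\sigma)). \tag{11}$$

## 4. Estimates for the two terms

### A lower bound by volume

Define
$$\gamma_d=\frac{4(e/2)^d}{d^2\,(d-2)!\,|B_1|}.$$
Then
$$\tau_d/\gamma_d=\theta_d<1. \tag{12}$$
Indeed, $(e/2)^d\tau_d/\gamma_d=\frac14(2\pi)^{1-d}|\mathbb S^{d-1}|^2(d-2)!$. This equals $1$ for $d=3$, and is multiplied by $(d-1)/d$ when $d$ increases by $2$.

**Lemma 4.** Let $X=-X$ be bounded and measurable, and let $\kappa>0$. Let $Q_X^\pm$ be the restriction of $Q_X$ to $\ker(J\mp1)$. For either sign,
$$\liminf_{\sigma\to\infty}\sigma^{-d}\log\det(1+\kappa Q_X^\pm)\ge\tfrac12\gamma_d|X|.$$

*Proof.* The argument uses the familiar submodularity of $\log\det$. Let $e_x$ be the projection of the function $\omega\mapsto e^{\sigma\omega\cdot x}$ onto the chosen parity. Then $Q_X^\pm=\int_X\langle\,\cdot\,,e_x\rangle e_x\,dx$.

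In polar coordinates, $r\mapsto Q^\pm_{X\cap B_r}$ is the integral of a bounded function with values in the trace class. Differentiating its log determinant in $r$ and integrating gives
$$\begin{aligned}\log\det(1+\kappa Q_X^\pm)&=\int_X\kappa\big\langle(1+\kappa Q^\pm_{X\cap B_{|x|}})^{-1}e_x,e_x\big\rangle\,dx\\
&\ge\int_X\kappa\big\langle(1+\kappa Q^\pm_{B_{|x|}})^{-1}e_x,e_x\big\rangle\,dx.\end{aligned} \tag{13}$$

The last integrand can be computed. For a spherical harmonic $Y$ of degree $\ell$, the Funk–Hecke formula gives $u_Y(x)=p_\ell(\sigma|x|)Y(x/|x|)$, where
$$p_\ell(s)=2\pi^{d/2}\sum_{k\ge0}\frac{(s/2)^{\ell+2k}}{k!\,\Gamma(\ell+k+d/2)}.$$
These harmonics form a space of dimension $m_\ell\sim2\ell^{d-2}/(d-2)!$. On it, $Q_{B_r}$ acts as the scalar
$$\alpha_\ell=\int_0^rp_\ell(\sigma t)^2\,t^{d-1}dt\le\frac{r^d\,p_\ell(\sigma r)^2}{2\ell+d}.$$
The inequality holds because $s^{-\ell}p_\ell(s)$ is increasing. By the addition theorem, the last integrand in (13) at $|x|=r$ equals
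$$\frac1{d|B_1|}\sum_{(-1)^\ell=\pm1}m_\ell\,\frac{\kappa p_\ell(\sigma r)^2}{1+\kappa\alpha_\ell}. \tag{14}$$

Fix $r>0$ and a small $\eta>0$. Keep only the terms with $\eta\sigma r\le\ell\le(e/2-\eta)\sigma r$. For these, the first term of the series and Stirling's formula give
$$p_\ell(\sigma r)\ge c\,\ell^{-d}\Big(\frac{e\sigma r}{2\ell}\Big)^\ell\ge e^{c'\sigma}$$
for large $\sigma$. So the fraction in (14) is at least $(1-o(1))\,2\ell/r^d$, uniformly in these $\ell$.

Sum over one parity, and then let $\eta\to0$. The lower limit of $\sigma^{-d}$ times (14) is at least
$$\frac1{d|B_1|}\cdot\frac{2(e/2)^d}{d\,(d-2)!}=\frac{\gamma_d}2.$$
Fatou's lemma in (13) completes the proof. ∎

**Corollary 5.** If $P$ is definite on $X$, then
$$\liminf_{\sigma\to\infty}\sigma^{-d}\,\Phi(A(\sigma))\ge\gamma_d\operatorname{sym}(X)\,|X|.$$
Consequently, for an admissible obstacle or a definite potential, $(*)$ holds provided that $E(\sigma)=\mathcal E(A(\sigma))$ satisfies (1).

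*Proof.* Choose $x_0$ attaining $\operatorname{sym}(X)$. Put $X_0=X\cap(2x_0-X)$ and $X_1=X_0-x_0$, so that $X_1=-X_1$.

Let $U$ be multiplication by $e^{\sigma\omega\cdot x_0}$. Then $Q_{X_0}=UQ_{X_1}U$ and $UJ=JU^{-1}$. So $Q_{X_0}J$ is similar to $Q_{X_1}J$. Since $Q_{X_1}$ commutes with $J$, (8) and (10) give
$$\Phi(A(\sigma))\ge\Phi(\kappa Q_{X_0})=\Phi(\kappa Q_{X_1})=\log\det(1+\kappa Q_{X_1}).$$
Apply Lemma 4 to both parities to get the first assertion.

The second follows from (11) and Proposition 3. The condition on $\gamma$ holds automatically if $\operatorname{vol}(P)=0$ or $d\equiv3\pmod4$. Otherwise, by (12), it is the condition $\operatorname{sym}(K)>\theta_d$. ∎

### An upper bound for the cancellation

The next lemma is a deterministic version of Wegner's averaging argument [W].

**Lemma 6.** Let $(A_t)$ be nonnegative operators indexed by a compact interval $T$. Suppose that they all satisfy (9) with the same constants and the same $\sigma\ge1$. Suppose also that, for some $\beta>0$,
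$$A_{t'}\ge\big(1+\beta(t'-t)^2\big)A_t\qquad(t<t'). \tag{15}$$
Then there are $t_1,\dots,t_N\in T$, with $N\le C\sigma^{d-1}$, such that
$$\mathcal E(A_t)\le C+\sum_{j=1}^N\log\Big(1+\frac2{\beta(t-t_j)^2}\Big)\qquad(t\in T).$$
Here $C$ depends only on $d$ and the constants in (9).

*Proof.* Write $\mu_j(t)=\mu_j^{-\varepsilon}(A_t)$. By (9), we can choose $N\le C\sigma^{d-1}$ so that $\mu_j(t)\le\frac12\exp(-\frac c2j^{1/(d-1)})$ for all $j>N$. Since $h(\mu)\le3\mu$ on $[0,\frac12]$, these terms have bounded sum.

Fix $j\le N$. By (10) and (15),
$$\mu_j(t')\ge\big(1+\beta(t'-t)^2\big)\mu_j(t)\qquad(t<t').$$
Let $t_j=\sup\{t:\mu_j(t)<1\}$, or $t_j=\min T$ if this set is empty. Comparing $t$ with intermediate points tending to $t_j$ gives
$$\mu_j(t)\ge1+\beta(t-t_j)^2\ \ (t>t_j),\qquad\mu_j(t)\le\frac1{1+\beta(t-t_j)^2}\ \ (t<t_j).$$
The bound follows from $h(0)=0$, $h(1/\mu)=h(\mu)$, and $h(1+x)=\log(1+2/x)$ for $x>0$. ∎

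**Corollary 7.**

(i) If $A(\sigma')\ge(1+\beta(\sigma'-\sigma)^2)A(\sigma)$ for all large $\sigma<\sigma'$, then $\mathcal E(A(\sigma))$ satisfies (1).

(ii) Let $A_t(\sigma)$, $t\in T$, belong to a family of definite scatterers with the same sign $\varsigma$. Suppose that (9) and (15) hold uniformly for $\sigma\ge\sigma_0$. Then $\mathcal E(A_t(\sigma))$ satisfies (1) for all $t$ outside a set of logarithmic capacity zero.

*Proof.* (i) Lemma 6 on $[k,k+1]$ gives $\int_k^{k+1}\mathcal E(A(\sigma))\,d\sigma\le Ck^{d-1}$. This implies (1).

(ii) The eigenvalues are monotone in $t$ and continuous in $\sigma$, hence jointly Borel. So the set of $t$ for which (1) fails is Borel.

Suppose this set has positive capacity. By Frostman's theorem [R, §3.3], it carries a probability measure $m$ with $\sup_{s}\int\log\frac1{|t-s|}\,dm(t)<\infty$. Lemma 6 then gives
$$\int\mathcal E(A_t(\sigma))\,dm(t)\le C\sigma^{d-1}.$$
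By Tonelli's theorem, (1) holds for $m$-almost every $t$. This is a contradiction. ∎

## 5. Proofs of Theorem 1 and of Theorem 2(a), (c)

### Central symmetry: Theorems 1(a) and 2(a)

Put the center of symmetry at $0$. Then $P$ is definite on a set $X=-X$, and $A(\sigma)$ commutes with $J$. On functions of parity $\varepsilon$ we have $\varepsilon J=1$. By (3) and (8), the scattering determinant of $P^\varepsilon$ at $i\sigma$ is therefore
$$\det\big(1+A(\sigma)|_{\ker(J-\varepsilon)}\big)\ge\det(1+\kappa Q_X^\varepsilon).$$

By Lemma 4, the lower bound in Proposition 3 holds for $P^\varepsilon$ with $E=0$ and any $\gamma<\frac12\gamma_d|X|$. For potentials, $\operatorname{vol}(P^\varepsilon)=0$. For obstacles, $X=K$, and (12) gives
$$\tau_d\operatorname{vol}(P^\varepsilon)=\tfrac12\tau_d|K|<\tfrac12\gamma_d|K|.$$
In both cases Proposition 3 applies. Thus $P^\varepsilon$, and hence $P$, has at least $cr^d$ resonances of modulus at most $r$ for all large $r$. ∎

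### Enlarging an obstacle

Write $q_{K,\sigma}$ to show the dependence on $K$.

**Lemma 8.** If $K$ and $K'$ are obstacles with $K+\overline B_\delta\subset K'$, then for either boundary condition
$$|q_{K',\sigma}(f)|\ge\Big(1+\frac{\sigma^2\delta^2}d\Big)\,|q_{K,\sigma}(f)|.$$

*Proof.* Let $m$ be the uniform probability measure on $\partial B_\delta$. Convolution with $m$ multiplies every function $e^{\sigma\omega\cdot x}$ by the same number,
$$\iota=\int\cosh(\sigma z_1)\,dm(z)\ge1+\frac{\sigma^2\delta^2}{2d}.$$
Hence $m*u=\iota u$ and $m*\nabla u=\iota\nabla u$.

Let $w$ be the minimizer in (4) for $K'$. Then $\iota^{-1}m*w$ equals $u$ on $K$, so it is a competitor for $K$. Convolution with $m$ does not increase the norm in (4). Therefore $q_{K,\sigma}\le\iota^{-2}q_{K',\sigma}$. The same argument applies to the field $p$ in (5). ∎

### Theorem 1(b)

Translate $K$ so that it is star-shaped with respect to $\overline B_a$. Then
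$$\sigma K+\overline B_{a(\sigma'-\sigma)}\subset\sigma'K\qquad(\sigma<\sigma').$$
Rescaling (4) or (5) gives $\sigma^{d-2}q_{K,\sigma}(f)=q_{\sigma K,1}(f)$. Lemma 8, applied to $\sigma K$ and $\sigma'K$ at spectral parameter $1$, gives
$$A(\sigma')\ge\Big(1+\frac{a^2}d(\sigma'-\sigma)^2\Big)A(\sigma).$$
Apply Corollaries 7(i) and 5. ∎

### Theorem 1(c)

Lemma 8 gives (15) with $\beta=a^2/d$ for every $\sigma\ge1$. The bound (9) is uniform because $K_t\subset K_1$. Apply Corollaries 7(ii) and 5. ∎

### Theorem 2(c)

A countable union of Borel sets of capacity zero has capacity zero. So it suffices to treat $V=\pm tW$, with $W\ge0$ and $t$ in a compact interval $T\subset(0,\infty)$.

If $0\le tz\le\frac12$, then
$$\partial_t\log\frac t{1\pm tz}=\frac1{t(1\pm tz)}\ge\frac2{3t}.$$
By (7) and the spectral theorem, $A_{t'}(\sigma)\ge(t'/t)^{2/3}A_t(\sigma)$ for $t<t'$ in $T$ and all large $\sigma$. This implies (15), with $\beta$ depending only on $T$. Apply Corollaries 7(ii) and 5. ∎

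## 6. Proof of Theorem 2(b)

We first show that subsolutions concentrate at the boundary of a convex set.

**Lemma 9.** Let $L$ be a bounded convex set containing $B_a$. Let $g\in C^1$ satisfy $g\ge g_0>0$ near $\overline L$. Let $\phi\in W^{2,p}_{\rm loc}(\mathbb R^d)$, $p>d$, satisfy $\phi\ge0$ and $\Delta\phi\ge\sigma^2\phi$. Then
$$\int_L\operatorname{div}(xg\phi)\ge a\,g_0\,\sigma\int_L\phi.$$

*Proof.* Both integrands are continuous. Approximating $L$ from outside, we may assume that it is smooth and convex.

Solve $(-\Delta+\sigma^2)\zeta=\sigma^2$ in $L$, with $\zeta=0$ on $\partial L$. For $y\in\partial L$, the function $1-e^{\sigma(x-y)\cdot\nu(y)}$ solves the same equation, is nonnegative on $\overline L$, and vanishes at $y$. By the maximum principle it dominates $\zeta$, and $\zeta\ge0$. Hence $0\le-\partial_\nu\zeta\le\sigma$ on $\partial L$.

Green's formula now gives
$$\sigma^2\int_L\phi=\int_L\zeta\,(-\Delta+\sigma^2)\phi-\int_{\partial L}\phi\,\partial_\nu\zeta\le\sigma\int_{\partial L}\phi.$$
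Since $x\cdot\nu\ge a$ on $\partial L$, the divergence theorem finishes the proof. ∎

Let $V=\varsigma(gV_0+V_1)$ with $\varsigma=\pm1$. Translate so that every nonempty superlevel set of $V_0$ contains $B_a$. The interior $U$ of $\{V_0>0\}$ is the increasing union of the interiors of these convex sets. So $V_0$ has a positive lower bound on each compact subset of $U$. In particular, $|V|\le CV_0$.

Let $\psi$ and $\rho=V\psi$ be as in (6), and put
$$\phi=|\psi|^2,\qquad\mathcal I=\int V_0\,\phi.$$
All constants below are independent of $f$ and $\sigma$. Since $\Delta\psi=(\sigma^2+V)\psi$, we have $\phi\in W^{2,p}_{\rm loc}$ for all finite $p$, and
$$\Delta\phi\ge2|\nabla\psi|^2+\sigma^2\phi. \tag{16}$$

**Step 1: $V_1$ is negligible.** Test (16) against a nonnegative function in $C_c^\infty(U)$ that equals $1$ on $\operatorname{supp}V_1$. This gives
$$\int_{\operatorname{supp}V_1}\big(2|\nabla\psi|^2+\sigma^2\phi\big)\le C\mathcal I.$$
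By the Cauchy–Schwarz inequality,
$$\int|V_1|\,(\phi+|\nabla\phi|)\le C\sigma^{-1}\mathcal I. \tag{17}$$

**Step 2: $P$ is definite.** We have $\|G\|\le\sigma^{-2}$ and $\|\rho\|^2\le C\mathcal I$. By (6) and (17), for large $\sigma$,
$$c\,\mathcal I\le\varsigma q_\sigma(f)\le C\,\mathcal I. \tag{18}$$
Also $u=\psi+G\rho$, so $\int_{B_a}|u|^2\le C\mathcal I$. Hence $P$ is definite on $B_a$.

**Step 3: a dilation identity.** We claim that, for fixed $f$,
$$\sigma\partial_\sigma\big(\sigma^{d-2}q_\sigma(f)\big)=\sigma^{d-2}\int V\,\big(x\cdot\nabla\phi+(d-2)\phi\big). \tag{19}$$

Let a dot denote $\sigma\partial_\sigma$. Then $\dot u=x\cdot\nabla u$. The convolution kernel of $G$ has the form $\sigma^{d-2}G_1(\sigma x)$, so $\dot G(x)=(d-2)G(x)+x\cdot\nabla G(x)$. As $\nabla G$ is odd and locally integrable,
$$\langle\dot G\rho,\rho\rangle=(d-2)\langle G\rho,\rho\rangle+2\operatorname{Re}\langle x\cdot\nabla(G\rho),\rho\rangle.$$

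The operator $\mathcal T=V(1+GV)^{-1}$ is self-adjoint, with $\dot{\mathcal T}=-\mathcal T\dot G\mathcal T$ and $\mathcal Tu=\rho$. Differentiating the first expression in (6) gives
$$\dot q_\sigma=2\operatorname{Re}\langle x\cdot\nabla u,\rho\rangle-\langle\dot G\rho,\rho\rangle
=\int V\,x\cdot\nabla\phi-(d-2)\langle G\rho,\rho\rangle.$$
Adding $(d-2)$ times the second expression in (6) proves (19).

**Step 4: monotonicity.** Apply Lemma 9 to each nonempty set $\{V_0>s\}$ and integrate in $s$. This gives
$$\int V_0\operatorname{div}(xg\phi)\ge c\sigma\,\mathcal I.$$
On $\operatorname{supp}V_0$ we have $\operatorname{div}(xg\phi)=g\,x\cdot\nabla\phi+O(\phi)$. Combining this with (17) and (19),
$$\sigma\partial_\sigma\big(\sigma^{d-2}\varsigma q_\sigma(f)\big)\ge\sigma^{d-2}(c\sigma-C)\,\mathcal I.$$

By (18), $\partial_\sigma\langle A(\sigma)f,f\rangle\ge c'\langle A(\sigma)f,f\rangle$ for large $\sigma$. Therefore, for all large $\sigma<\sigma'$,
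$$A(\sigma')\ge e^{c'(\sigma'-\sigma)}A(\sigma)\ge\Big(1+\tfrac12c'^2(\sigma'-\sigma)^2\Big)A(\sigma).$$
Corollaries 7(i) and 5 give $(*)$. ∎
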